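\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RR}{\mathbb R}
\newcommand{\Th}{\mathsf{Th}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ctwo}{\ensuremath{\mathrm{C}_2\mathrm{MSO}}}

\begin{document}

\title[The reach of the composition method]{The reach of the composition method:\\ a grid theorem for relational structures}
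\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The composition method decides the monadic second-order theory of structures that are assembled by disjoint unions and quantifier-free operations. We prove a converse for every finite relational signature. Either a class of finite structures can be assembled using finitely many such operations, or it transduces all grids in monadic second-order logic with a parity predicate.

This establishes the parity version of Seese's conjecture for relations of arbitrary arity. Courcelle and Oum proved it for graphs. It also shows that the classical operations are complete: whatever can be generated by finitely many computable operations with Feferman--Vaught--Mostowski theorems for this logic can already be generated by the classical ones.

The proof reduces arbitrary structures to graphs. We use indiscernible sequences to find a definable family of sets that detects every complicated cut, and linear algebra to show that the logic can quantify over its subfamilies.
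\end{abstract}

\maketitle

\section{Introduction}

The \emph{composition method} computes the theory of a structure from an expression that builds it out of small pieces. It applies when each operation $H$ in the expression satisfies a Feferman--Vaught--Mostowski (FVM) theorem \cite{Mos52,FV59,Mak04}, that is, an implication
\begin{equation}\label{eq:fvm}
A_1\equiv_k B_1,\ \dots,\ A_n\equiv_k B_n
\quad\Longrightarrow\quad
H(A_1,\dots,A_n)\equiv_k H(B_1,\dots,B_n),
\end{equation}
where $\equiv_k$ is agreement on sentences of quantifier rank at most $k$. Jakl, Marsden and Shah \cite{JMS25} give categorical conditions that yield such theorems, uniformly in the logic, the operation and the relational signature. Their motivating application is Courcelle's theorem for monadic second-order logic (MSO) \cite{JMS22}.

A general source of FVM theorems raises the question of how far the method can reach. The classical operations for MSO are disjoint union and the quantifier-free redefinition of relations. Call a class of finite structures \emph{composable} if finitely many of these operations generate all of its members from one-element structures. Could new operations take us beyond the composable classes? Could a class have a decidable monadic theory for some entirely different reason?

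Seese \cite{See91} conjectured that decidability of a monadic theory always comes from an interpretation in trees, which for finite structures amounts to composability. Courcelle and Oum \cite{CO07} proved this for graphs and for the logic \Ctwo, which adds to MSO a predicate for sets of even size. Their proof views the adjacency matrix as a binary matroid and applies the matroid grid theorem \cite{GGW07}. This depends on the relation being binary. To our knowledge the question has remained open even for a single ternary relation.

We answer it for all finite relational signatures. By Theorem~\ref{t:main}, every class $\CC$ of finite structures satisfies exactly one of the following:
\begin{enumerate}
\item $\CC$ is composable, or
\item a \Ctwo{} transduction produces all square grids from $\CC$.
\end{enumerate}
Hence every class with a decidable \Ctwo{} theory is composable. In particular, so is every class generated by finitely many computable operations satisfying \eqref{eq:fvm} for \Ctwo{} (Corollary~\ref{c:fvm}).

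The obvious reductions to graphs fail. The Gaifman graph of a dense relation is typically complete, and the graph of incidences between tuples and elements has too many vertices to be produced by a transduction. We use instead the incidence graph between the elements and a carefully chosen definable family of \emph{sets}.

Section~\ref{s:prelim} introduces width and the model theory of classes that do not transduce grids. In Section~\ref{s:ladders} we show that, in such a class, a complicated cut splits many classes of an equivalence relation defined with parameters. Section~\ref{s:thin} replaces all these equivalence relations by a single family of \emph{thin} sets. Section~\ref{s:linear} shows that this family has linear size, and Section~\ref{s:quantifying} that \Ctwo{} can quantify over its subfamilies. The theorem for graphs then applies to its incidence graph. Section~\ref{s:main} deduces the main theorem and its consequences.

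\subsection*{Related Work}
Cases of Seese's conjecture are known for particular classes of graphs \cite{Cou06,DS20}, for incidence structures \cite{See91,BC10}, and for matroids representable over a finite field \cite{HS06}. Blumensath introduced partition width, an analogue of clique-width for arbitrary signatures \cite{Blu06}. He bounded it by an infinite cardinal for structures without a monadically definable pairing function \cite{Blu11b}, building on \cite{BS85,She86}. A bound of that kind gives no information about finite structures. For graphs, recent work characterises bounded linear clique-width by transductions \cite{BO25} and shows that decompositions are definable \cite{Sie26}. We do not use these two results.

Our main external tools are the theorem of Courcelle and Oum and the characterisations of monadic NIP by Braunfeld and Laskowski \cite{BL21,BL22}. Several ideas also have earlier sources. The position of an element relative to an indiscernible sequence is studied in \cite{Blu11a,Sim15}. The use of sampling in Section~\ref{s:linear} is inspired by bounds on neighbourhood complexity such as \cite{DEM24}. Repeated merging of near twins goes back to \cite{CW89}. Modular counting is used to access the members of a laminar family in \cite{Boj23,CGK24}, and Section~\ref{s:quantifying} achieves the same for families that need not be laminar.

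\section{Preliminaries}\label{s:prelim}

\subsection{Relational structures and width}
Signatures are finite and relational, and the members of a class are finite non-empty structures unless we say otherwise. CMSO extends MSO by predicates for the size of a set modulo any integer, and \Ctwo{} allows only the modulus $2$. A formula \emph{with colours} has additional free set variables. Bounds asserted for such a formula hold for all values of these variables. A transduction colours its input, takes a fixed number of copies, and defines the output by formulas \cite{CE12}. We say that $\CC$ \emph{transduces} $\CD$ if a single \Ctwo{} transduction produces every member of $\CD$ from some member of $\CC$.

A \emph{quantifier-free operation} keeps the universe of a structure and defines the relations of a new signature by quantifier-free formulas. The operations witnessing that a class is composable may use auxiliary signatures.

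A \emph{decomposition} of a finite set is a tree of maximum degree three whose leaves are the elements of the set. Every edge splits the set into two \emph{sides}. Let $A$ be a structure whose relations have arity at most $r$. The \emph{index} of $X\subseteq A$ is the number of quantifier-free types over $A\setminus X$ of tuples from $X$ of length at most $r$. The \emph{width} of $A$ is the least $k$ such that all sides of some decomposition have index at most $k$. This is a variant of partition width, and the next lemma is standard \cite{Blu06}.

\begin{lem}\label{l:composable}
A class of bounded width is composable.
\end{lem}
\begin{proof}
Root the decomposition at the midpoint of an edge. For a node with leaf set $X$, let $A_X$ be the structure on $X$ with one relation for each type counted by the index of $X$. Suppose the children of the node have leaf sets $X_1$ and $X_2$. The type of a tuple from $X$ is determined by the types of its parts in $X_1$ and $X_2$, as we can exchange first one part and then the other. So $A_X$ arises from $A_{X_1}$ and $A_{X_2}$ by renaming relations, taking the disjoint union, and applying a quantifier-free operation. If the types are numbered $1,\dots,k$, only finitely many operations occur. At the root, the types determine the relations of $A$.
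\end{proof}

\subsection{Tame classes}
A class is \emph{tame} if it does not transduce the class of square grids. The expansions of the members of a tame class by a fixed number of colours again form a tame class. Recall that the rank-width of a graph is defined like width, with the $\F$-rank of the adjacency matrix between the two sides in place of the index. It is bounded exactly when clique-width is bounded \cite{OS06}.

\begin{thm}[Courcelle and Oum \cite{CO07}]\label{t:co}
A tame class of graphs has bounded rank-width.
\end{thm}

\emph{From here to the end of Section~\ref{s:quantifying} we fix a tame class $\CC$, and formulas are \Ctwo{} formulas.}

A formula $\varphi(x,y)$ with parameters and colours defines a matrix $G$ over $\F$ on each $A\in\CC$. The function
\[ \lambda_\varphi(L)=\rk G[L,A\setminus L]+\rk G[A\setminus L,L] \]
is symmetric and submodular. By Theorem~\ref{t:co} and the usual encoding of directed graphs as undirected ones, these binary relations have bounded clique-width. So there is $k=k(\varphi)$ such that $\lambda_\varphi\le k$ on all sides of some decomposition of $A$.

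We identify subsets of a set $A$ with vectors in $\F^A$. A finite family $\CV$ of vectors has \emph{branch-width} at most $k$ if $\dim(\langle L\rangle\cap\langle\CV\setminus L\rangle)\le k$ for all sides $L$ of some decomposition of $\CV$. This is preserved by deleting vectors and by factoring out the span of some of them. The branch-width of a family of subsets of $A$ is at most the rank-width of its incidence graph with $A$ \cite{Oum05}. The \emph{trace} of a set $C$ on a set $Z$ is $C\cap Z$.

\begin{lem}\label{l:binary}\leavevmode
\begin{enumerate}
\item For each $\varphi(x,y)$ with colours there is $c$ such that, in every $A\in\CC$, the sets $\varphi(a,\cdot)$ have at most $c|Z|$ traces on any non-empty $Z\subseteq A$.
\item A family of vectors over $\F$ of branch-width at most $k$ and rank $n$ contains at most $3\cdot4^k n$ distinct non-zero vectors.
\end{enumerate}
\end{lem}
\begin{proof}
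In a decomposition, the subtree spanned by $Z$ consists of fewer than $2|Z|$ paths without branching. The leaves hanging from one such path form the intersection of two sides. So the complement of $Z$ is a union of at most $2|Z|$ sets on which the relevant submodular function is at most $2k$. In (1), each of these sets contributes at most $4^k$ traces. In (2), take $Z$ to be a basis. Then each of these sets has rank at most $2k$.
\end{proof}

We also need a familiar selection principle. From a sufficiently large, or infinite, family of sets we can choose arbitrarily many, or infinitely many, sets $S_j$ and points $w_j$ such that
\begin{equation}\label{eq:select}
w_j\in S_j \iff w_j\notin S_h\qquad\text{for all } j<h.
\end{equation}
To do so, take a point that distinguishes two members, choose $S_1$ from the smaller of the two resulting subfamilies, and continue in the larger one.

\subsection{Indiscernible sequences}
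Expand the members of $\CC$ by a relation for every formula whose free variables are element variables. Let $\Th(\CC)$ be the common first-order theory of these expansions. Its first-order formulas are thus the same as \Ctwo{} formulas. We work in sufficiently saturated and homogeneous models of $\Th(\CC)$, and refer to \cite{Sim15} for background.

Sequences are indexed by $\RR$ or by open subsets of $\RR$. An \emph{element} of a sequence is an entry of one of its tuples. To \emph{extract} means to use Ramsey's theorem and compactness to replace given sequences by mutually indiscernible ones over given parameters, keeping every formula that held of all increasing tuples. In particular, if some sequences are mutually indiscernible over $B$, then any tuple can be moved by an automorphism fixing $B$ so that they are also mutually indiscernible over that tuple. Here $B$ may include codes of definable sets.

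An element $c$ \emph{cuts} an indiscernible sequence $I$ if $I$ is not indiscernible over $c$.

\begin{prop}\label{p:nip}
Every completion of $\Th(\CC)$ is NIP and satisfies:
\begin{itemize}
\item[\textup{(M1)}] No element cuts two mutually indiscernible sequences.
\item[\textup{(M2)}] If no element of a set $B$ cuts $I$, then $I$ is indiscernible over $B$.
\end{itemize}
\end{prop}
\begin{proof}
Conditions (M1) and (M2) are dp-minimality and endless indiscernible triviality. Both hold in every monadically NIP theory \cite[Theorem~1.1, as corrected]{BL21}. It suffices to check monadic NIP for the reduct to finitely many relations. Let $\CD$ be the class of induced substructures of the corresponding reducts of the expanded members of $\CC$. Then $\CC$ transduces $\CD$.

If a completion of the theory of $\CD$ had the independence property, a formula in two single variables with parameters would witness it \cite{Sim21}. Then $\CD$ would transduce all bipartite graphs, including the grids. So the theory of $\CD$ is NIP. For a hereditary class of relational structures, NIP implies monadic NIP \cite[Theorem~1.1]{BL22}. Finally, the reduct of any model of $\Th(\CC)$ is a model of the theory of $\CD$.
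\end{proof}

By (M2), two indiscernible sequences are mutually indiscernible exactly when no element of either cuts the other. For $U\subseteq\RR$ we write $I_U$ for the part of $I$ indexed by $U$.

\begin{lem}\label{l:position}
Suppose $c$ cuts $I=(\bar a_t)_{t\in\RR}$. There is a number $\pos(c)$, the \emph{position} of $c$, such that $c$ cuts $I_U$, for an open interval $U$, if and only if $\pos(c)\in U$. If no element of $B$ has its position in $U$, then $I_U$ is indiscernible over $B\cup I_{\RR\setminus U}$.
\end{lem}
\begin{proof}
Let $t$ be the supremum of the $s$ such that $c$ does not cut $I_{<s}$. Then $c$ does not cut $I_{<t}$. For $s>t$ it cuts $I_{<s}$, so by (M1) it does not cut $I_{>s}$. Hence it does not cut $I_{>t}$, and $t$ is finite. By (M2), the type over $c$ of a tuple from $I$ depends only on the order of its indices relative to $t$. So $c$ cuts $I_U$ whenever $t\in U$. The last assertion follows from (M2).
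\end{proof}

If $(\bar u_t,\bar v_t)_t$ is indiscernible and $(\bar u_t)_t$ is indiscernible over $(\bar v_t)_t$, then these two sequences are mutually indiscernible. Indeed, any parameters $\bar u_t$ can be moved far to the left. Two coordinates $u,v$ of an indiscernible sequence are \emph{tied} if $v_t$ cuts $(u_s)_s$. This relation is symmetric by the observation just made, and transitive by (M1). An indiscernible sequence is \emph{linked} if any two of its coordinates are tied.

\begin{lem}\label{l:linked}
Let $I$ be linked and $K$ indiscernible, and suppose $I$ is indiscernible over an infinite subsequence of $K$. If some element of $I$ cuts $K$, then every coordinate of $I$ has an element that cuts $K$.
\end{lem}
\begin{proof}
Suppose no $v_t$ cuts $K$. Then $K$ is indiscernible over $(v_t)_t$. Parameters from $K$ can therefore be moved into the given subsequence, so $K$ and $(v_t)_t$ are mutually indiscernible. Every element of $I$ cuts $(v_t)_t$, and by (M1) none cuts $K$.
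\end{proof}

\section{Ladders in sets of large index}\label{s:ladders}

As a first example, let $A$ be a cyclic order, given by its ternary relation. A set $X$ has large index when it consists of many intervals. We then find many pairs of consecutive points $x\in X$ and $y\notin X$. Using parameters, we can cut the circle and group consecutive points into pairs, so that $X$ splits many classes of a definable equivalence relation. We show that this is what happens in every tame class.

For a sequence $I=(\bar a_t)_{t\in\RR}$ and a fixed $m$, a \emph{block} is a concatenation of $m$ members of $I$ in increasing order. It is a \emph{left} or \emph{right} block for $t$ if all its indices are below or above $t$, respectively.

\begin{defi}
A \emph{ladder} is a linked sequence of finite tuples with two distinguished coordinates $x,y$, for which there is a formula $E(\cdot,\cdot;\bar p,\bar q)$ as follows. It defines a partial equivalence relation for all values of $\bar p,\bar q$, and
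\[ E(x_t,y_t;\bar p,\bar q)\qquad\text{and}\qquad \neg E(x_s,x_t;\bar p,\bar q) \]
whenever $s\neq t$, and $\bar p$ and $\bar q$ are a left and a right block for both $s$ and $t$.
\end{defi}

A sequence \emph{satisfies} a formula if all its increasing tuples do. A \emph{limit cut} is a saturated model $(M,X)$ of the common theory of the pairs $(A,X)$, where $A$ is an expanded member of $\CC$ and $X\subseteq A$. Indiscernibility and definability never refer to the predicate $X$.

\begin{prop}\label{p:ladder}
There is a formula $\theta$ such that:
\begin{enumerate}
\item every indiscernible sequence satisfying $\theta$ is a ladder, and
\item every limit cut $(M,X)$ of infinite index contains such a sequence with $x_t\in X$ and $y_t\notin X$ for all $t$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(M,X)$ have infinite index.

\smallskip\noindent\emph{Step 1: a binary formula.}
For some atomic formula $R$, the tuples $\bar u$ from $X$ define infinitely many relations $R(\bar u,\cdot)$ on $M\setminus X$. Using \eqref{eq:select}, extract an indiscernible sequence $(\bar u_t,\bar v_t)_t$ with $\bar u_t$ in $X$ and $\bar v_t$ outside $X$, on which the truth value of $R(\bar u_s,\bar v_t)$ is not constant. By (M2), some coordinate $v$ of $\bar v$ cuts $(\bar u_t)_t$. By symmetry and (M2) again, some coordinate $u$ of $\bar u$ is tied to $v$. Put $I=(u_t,v_t)_t$.

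An increasing tuple from $(u_s)_s$ can be moved to the left of $t$ one entry at a time, and some such move changes its type over $v_t$. So there is a formula $\varphi$ such that
\begin{equation}\label{eq:phi}
\varphi(u_s,v_t;\bar p,\bar q)\ \text{ does not have the same truth value for } s<t,\ s=t \text{ and } s>t,
\end{equation}
where $\bar p,\bar q$ are a left and a right block for $s$ and $t$. This argument applies to every indiscernible sequence on which an atomic formula $R(\bar u_s,\bar v_t)$ is not constant. By compactness, finitely many formulas $\varphi$ suffice for all of them. We treat one $\varphi$ and take a disjunction at the end.

\smallskip\noindent\emph{Step 2: a preorder.}
Fix $\bar p,\bar q$ and consider only indices between them. Put $\lambda=\lambda_\varphi$ and $k=k(\varphi)$. For fixed $j$, the condition $\lambda(L)=j$ is definable. In this step we reason in a member of $\CC$ containing a long finite sequence that satisfies the relevant formulas true of $I$. The conclusions transfer to $M$.

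By \eqref{eq:phi}, the matrix $(\varphi(u_s,v_t))_{s,t}$ on $n$ indices has rank at least $n-1$. Hence a set $L$ with $\lambda(L)\le k$ contains $u_t$ but not $v_t$ for at most $k+1$ indices, and conversely.

For finite sets of indices $S<S'$, let $\kappa(S,S')$ be the least $\lambda(L)$ over the sets $L$ that contain the pairs indexed by $S$ and avoid those indexed by $S'$. We claim that $\kappa(S,S')\le k$. In a decomposition with $\lambda\le k$ on all sides, some edge has at least a third of the $u_t$ on each side, and it splits at most $2k+2$ pairs. If the sequence is long enough, each side contains $2n$ whole pairs. Comparing medians, we find $n$ pairs on one side that all precede $n$ pairs on the other. The claim follows from the symmetry of $\lambda$ and indiscernibility.

In each argument, $\kappa$ is monotone, submodular, integer-valued and zero on the empty set. Its value is therefore attained on subsets of size at most $k$. So $\kappa(S,S')$ is the same for all $S<S'$ of size at least $k$.

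Fix $S<S'$ of size $k$, and from now on consider only indices between them. Call $L$ \emph{tight} if it attains $\kappa(S,S')$. By submodularity, tight sets are closed under union and intersection. Define a preorder by
\[ a\preceq b \iff \text{every tight set containing $b$ contains $a$.} \]
Since $\kappa(S\cup\{s\},S'\cup\{t\})=\kappa(S,S')$ for $s<t$, we have:
\begin{equation}\label{eq:noback}
\text{if $s<t$, then no element of pair $t$ is $\preceq$ an element of pair $s$.}
\end{equation}
The sets $\{a: a\preceq u_t\}$ are tight. A union of $k+2$ of them is tight as well, so it contains one of the corresponding elements $v_s$. Thus $v_s\preceq u_t$ for some $s\le t$. Likewise $u_s\preceq v_t$ for some $s\le t$.

If $u_t\preceq v_t\preceq u_t$, let $E$ be the equivalence relation of the preorder, put $x_t=u_t$ and $y_t=v_t$, and go to Step~4. Otherwise, by indiscernibility, one of the two relations just found holds for all $s<t$. Chaining it with the other through intermediate indices, and using \eqref{eq:noback}, we see that for $s<t$ both elements of pair $s$ are strictly below both elements of pair $t$.

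\smallskip\noindent\emph{Step 3: layers.}
Fix indices $t_-<t_+$ and let $Z=\{z: u_{t_-}\prec z\prec u_{t_+}\}$. Every $z\in Z$ cuts $I$. By Lemma~\ref{l:position}, $u_s\prec z$ for $s<\pos(z)$ and $z\prec u_s$ for $s>\pos(z)$.

Any finite strict partial order $Z$ can be divided into layers as follows. Let $D_i=Z_1\cup\dots\cup Z_i$, starting from $D_0=\emptyset$. The layer $Z_{i+1}$ consists of the elements of $Z\setminus D_i$ that are minimal in $Z\setminus D_i$, or are not above all of $D_i$. Then:
\begin{itemize}
\item[(a)] every $D_i$ is downward closed, and
\item[(b)] every element of $Z_i$ is below every element of $Z_j$ if $j\ge i+2$.
\end{itemize}
The layers are definable. Indeed, colour $Z_i$ by $i\bmod 4$. Two elements share a layer exactly when they have the same colour $\gamma$ and no element of colour $\gamma+2$ lies between them. One layer precedes another exactly when some element of the first is below some element of the second. So a formula can guess the colouring and check that it describes the ordered partition given by the recursion. The layers, their order and their parity therefore make sense in $M$.

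No layer contains both $u_s$ and $u_t$ for $s<t$. Otherwise $u_t$ is not minimal among the remaining elements, so some $z$ in an earlier layer satisfies $z\not\prec u_t$. Then $\pos(z)\ge t$ and $u_s\prec z$, contrary to (a). Between two elements of different positions there are infinitely many $u_t$. By (a), position is therefore monotone along the layers, and elements of equal or consecutive layers have the same position.

Let $t_-<t<t_+$. All layers between those of $u_t$ and $v_t$, inclusive, consist of elements of position $t$. Since $u_t\in X$ and $v_t\notin X$, they contain elements $x_t\in X$ and $y_t\notin X$ in equal or consecutive layers. This holds in finite structures, and so it holds in a limit cut. There are two ways of grouping consecutive layers into pairs. One of the two resulting equivalence relations, call it $E$, relates $x_t$ to $y_t$ for infinitely many $t$. It does not relate $x_s$ to $x_t$ for $s\ne t$.

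\smallskip\noindent\emph{Step 4: the formula.}
In both cases the parameters of $E$ and $\preceq$ form a left and a right block of $I$. Consider the quadruples $(u_t,v_t,x_t,y_t)$ and the following conditions: \eqref{eq:phi}; the two conditions on $E$ in the definition of a ladder; and that the truth value of $x_t\preceq u_s$ is not constant in $s$. These hold for our blocks. As $x_t$ and $y_t$ have position $t$, Lemma~\ref{l:position} shows that they hold for all blocks surrounding the indices involved. Extraction now gives an indiscernible sequence satisfying them, with $x_t\in X$ and $y_t\notin X$.

In any indiscernible sequence, these conditions tie $u$ to $v$, $x$ to $y$, and $x$ to $u$, by (M2). So the sequence is a ladder. Let $\theta$ be the disjunction of these conditions over the finitely many choices of $\varphi$ and $E$.
\end{proof}

\section{Thin sets}\label{s:thin}

The equivalence relation of a ladder depends on parameters, and hence on the cut. We cannot collect the classes for all parameters, because there may be too many of them.

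\begin{exa}\label{ex:tree}
Let $A$ be the set of leaves of an unrooted tree of large degree, with the relation ``the path from $a$ to $b$ meets the path from $c$ to $d$''. Two leaves $p,q$ define an equivalence relation, which groups the other leaves by the node at which they join the path from $p$ to $q$. A class consists of all branches at a node except two. These two vary independently, so a node of degree $n$ gives about $n^2/2$ classes. In contrast, it has only $n$ branches, and the branch containing $q$ still separates the later classes from the earlier ones.
\end{exa}

We now describe this distinction without reference to a tree.

\begin{defi}
A \emph{direction} of a definable set $C$ is an indiscernible sequence of single elements, indexed by $\RR$, with members both inside and outside $C$. The set $C$ is \emph{thin} if it does not have two mutually indiscernible directions. A formula $\psi(x;\bar u)$ is \emph{thin} if all its instances $\psi(\cdot;\bar a)$ are thin, in all models of $\Th(\CC)$.
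\end{defi}

A definable set is \emph{algebraic} over $B$ if it has finitely many images under the automorphisms fixing $B$. A non-empty proper subset of $\RR$ has infinitely many translates, so (M2) gives:
\begin{equation}\label{eq:alg}
\text{if $C$ is algebraic over $B$, then each direction of $C$ is cut by an element of $B$.}
\end{equation}
A set \emph{separates} two elements if it contains exactly one of them.

\begin{prop}\label{p:thin}
For every ladder and all $s<t$, some thin set separates $x_s$ from $x_t$ and $y_s$ from $y_t$.
\end{prop}
\begin{proof}
Let $I=(\bar a_t)_t$ be the ladder. By indiscernibility, it suffices to treat one pair $s<t$. Let $C_t$ be the $E$-class of $x_t$, for a left and a right block for $t$. An element of $C_t$ is related to $x_t$ but not to the nearby $x_s$, so it has position $t$. By Lemma~\ref{l:position}, $C_t$ does not depend on the blocks. If $C=C_0$ is thin, we are done. So let $P,Q$ be mutually indiscernible directions of $C$.

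\smallskip\noindent\emph{Step 1: each tail of the ladder cuts one direction.}
Choose a member $z$ of $P$ in $C$. As $z$ has position $0$, its type over $I$ is invariant under the order automorphisms of $\RR$ fixing $0$. By translating and extracting, we can add a coordinate to $I$ with $z_0=z$ and $z_t\in C_t$. It is tied to $x$, so $I$ remains a ladder. The tails $I_{<0}$ and $I_{>0}$ are mutually indiscernible over $z$ and the code of $C$. After moving $P,Q$ by an automorphism fixing $z$ and $C$, we may assume that they are also mutually indiscernible over $P$ and $Q$.

The set $C$ is definable from $z$ and two blocks, and $z$ does not cut $Q$. By \eqref{eq:alg}, an element of one tail cuts $Q$. By Lemma~\ref{l:linked} and indiscernibility, all elements of that tail do. The same holds for $P$, using a member of $Q$ in $C$. By (M1) the two tails are different. Reversing the order if necessary, we have:
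\begin{equation}\label{eq:tails}
\text{every element of $I_{<0}$ cuts $P$, and every element of $I_{>0}$ cuts $Q$.}
\end{equation}

Let $u$ be any coordinate of $I$. Since $u_{-1}$ cuts $P$ and $u_1$ does not, some formula with parameters in $P$ holds of all $u_t$ with $t<0$ and of none with $t>0$. By NIP, $(u_t)_t$ is not an indiscernible set. So some transposition of adjacent entries changes the type of an increasing tuple. It follows that
\begin{equation}\label{eq:gap}
u_2 \text{ cuts } I_{(1,2)\cup(2,3)}.
\end{equation}

\smallskip\noindent\emph{Step 2: for each coordinate $u$, the set $C$ is algebraic over $B=I_{<0}\cup\{z,u_2\}$.}
Suppose not. By \eqref{eq:select} there are copies $I^j=(\bar a^j_t)_{t<3}$ of $I_{<3}$ over $B$, with corresponding sets $C^j$, and elements $w_j$, such that $w_j\in C^j\iff w_j\notin C^h$ for $j<h$. By extraction we may assume that the two sequences
\begin{equation}\label{eq:halves}
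\bigl((\bar a^j_t)_j\bigr)_{t\in(1,2)}\qquad\text{and}\qquad \bigl((\bar a^j_t)_j\bigr)_{t\in(2,3)}
\end{equation}
are mutually indiscernible over all the other chosen elements. This preserves the type of each $I^j$. It also preserves the truth value of $w_j\in C^h$, as any right block can be used to define $C^h$. By a second extraction, we may assume that $(I^j,w_j)_{j\in\RR}$ is indiscernible.

Let $K^j=I^j_{(1,2)\cup(2,3)}$. By \eqref{eq:gap}, the element $u_2\in B$ cuts every $K^j$. So no two of them are mutually indiscernible. Reversing the order of the $j$ if necessary, some element of $K^j$ cuts $K^0$ for each $j>0$. The half of $K^j$ containing this element is linked, and is indiscernible over the opposite half of $K^0$. By Lemma~\ref{l:linked} and \eqref{eq:halves}, all elements of this half cut $K^0$. Let $\bar q^j$ be a block from this half, with the same indices for all $j$. Let $\bar p$ be a block of $I_{<-1}$. Then
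\[ w_j\in C^h\iff E(z,w_j;\bar p,\bar q^h). \]

The sequence $(w_j,\bar q^j)_{j>0}$ is indiscernible over $I^0$, which contains $z$ and $\bar p$. The displayed relation is not constant on it. By (M2), $w$ is therefore tied to a coordinate of $\bar q$. Applying Lemma~\ref{l:linked} to these two coordinates shows that $w_j$ cuts $K^0$ for all $j>0$.

Choose $j,h>0$ with $w_j\in C^h$. The elements $w_j$ and $\bar q^h$ cut $K^0$, so by (M1) they do not cut $I^0_{(-1,1)}$. Neither does $\bar p$. Hence $E(z_0,w_j;\bar p,\bar q^h)$ implies $E(z_{-1/2},w_j;\bar p,\bar q^h)$. Thus $z_{-1/2}$ and $z_0$ lie in the same class of the ladder $I^h$, a contradiction.

\smallskip\noindent\emph{Step 3: the separating set.}
Apply Step~2 to the coordinates $x$ and $y$. We get a finite tuple $\bar c$ from $I_{<0}\cup\{z\}$ and, for every element $w$, a finite family $\Phi(w)$ of sets, uniformly definable from $\bar c$ and $w$, such that $C\in\Phi(x_2)\cap\Phi(y_2)$. Include $z$ and a left block in $\bar c$, and fix a right block $\bar q$, so that $\bar c$ and $\bar q$ define $C$. Put
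\[ H=H(\bar c,\bar q)=\{w: C\in\Phi(w)\}. \]
All elements of $\bar c$ cut $P$, so none cuts $Q$. By \eqref{eq:alg}, every $w\in H$ cuts $Q$. Hence, by \eqref{eq:tails}, $H$ contains $x_2$ and $y_2$ but neither $x_{-1}$ nor $y_{-1}$. Moreover, $H$ is determined by $\bar c$ and $C$, so it is algebraic over $\bar c w$ for each $w\in H$.

\smallskip\noindent\emph{Step 4: $H$ is thin.}
Reindex $P$ so that the positions in $P$ of the elements of $\bar c$ lie in $(0,1)$. Then all of them cut $P_0=P_{(0,1)}$. By \eqref{eq:tails}, $P$ is indiscernible over $Q$ and $\bar q$. So the integer translations of $P$ extend to automorphisms fixing $Q$ and $\bar q$. Let $(P_n,\bar c_n)$ be the images of $(P_0,\bar c)$. All their elements cut $P$, so $Q$ is indiscernible over them.

Extract a sequence $D=(P_n,\bar c_n)_{n\in\RR}$ that is indiscernible over $Q$ and $\bar q$, and whose member at $0$ is still $(P_0,\bar c)$. Then $D$ and $Q$ are mutually indiscernible, and so are $P_0$ and $P_1$. Every element of a set $H(\bar c_n,\bar q)$ cuts $Q$, and hence does not cut $D$. By (M2), all these sets equal $H$. So $D$ is indiscernible over the code of $H$.

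Suppose $J,J'$ are mutually indiscernible directions of $H$. We may assume that $D$ is indiscernible over them. An element of $J$ or $J'$ that cuts $P_0$ would also cut $P_1$, so there is none. Take a member $w$ of $J'$ in $H$. It does not cut $J$, so by \eqref{eq:alg} an element of $\bar c$ cuts $J$. This element also cuts $P_0$. Thus $P_0$ and $J$ are not mutually indiscernible, and some member of $P_0$ cuts $J$. As $P_0$ is indiscernible over $J$, all its members do. By symmetry they all cut $J'$ too, contrary to (M1).
\end{proof}

Compactness turns the two propositions into a statement about finite structures.

\begin{thm}\label{t:detect}
There are a thin formula $\psi$ and a function $f$ with the following property. If $A\in\CC$ and $X\subseteq A$ has index greater than $f(n)$, then there are $x_1,\dots,x_n\in X$ and $y_1,\dots,y_n\notin X$ such that, for all $i<j$, some instance of $\psi$ separates $x_i$ from $x_j$ and $y_i$ from $y_j$.
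\end{thm}
\begin{proof}
A partial type in $\bar u$ and two sequences of variables expresses that the sequences are mutually indiscernible and that $\chi(\cdot;\bar u)$ separates the members indexed by $0$ and $1$ in each. So if $\chi(\cdot;\bar a)$ is thin, then $\chi(x;\bar u)\wedge\delta(\bar u)$ is a thin formula for some $\delta$ true of $\bar a$. Finitely many thin formulas can be merged into one, using equalities between extra parameters to choose among them.

By Proposition~\ref{p:thin} and compactness, a single thin formula $\psi$ provides the separating sets for all indiscernible sequences satisfying $\theta$. If $f(n)$ did not exist, there would be a limit cut of infinite index without the required $n$ pairs. This contradicts Proposition~\ref{p:ladder}.
\end{proof}

\section{Linear bounds on types and traces}\label{s:linear}

Lemma~\ref{l:binary} bounds the number of traces for binary formulas. In this section we extend it to the types of single elements for formulas of any arity, and then to the instances of a thin formula. Both proofs use the following observation.

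\begin{lem}\label{l:sample}
For all $\ell$ and $\varepsilon\in(0,1)$ there is $N$ such that any family of at least $N$ subsets of a finite set $Z$ has at least $\ell$ traces on a uniformly random subset of size $\lceil\varepsilon|Z|\rceil$, with probability at least $1/2$.
\end{lem}
\begin{proof}
There are at least $\log_2N$ points any two of which are separated by the family. For large $N$, the sample contains $2^\ell$ of them with probability at least $1/2$, by Chebyshev's inequality. At least $\ell$ traces are needed to separate these points.
\end{proof}

\subsection{Contracting relations}
For $T\in\F^{Z^r}$, a coordinate $j\le r$ and sets $\bar s=(s_i)_{i\ne j}$ with $s_i\subseteq Z$, define $G_{j,\bar s}(T)\in\F^Z$ by
\begin{equation}\label{eq:contract}
G_{j,\bar s}(T)(w)=\sum_{\substack{\bar u\in Z^r,\ u_j=w\\ u_i\in s_i\ (i\neq j)}} T(\bar u).
\end{equation}
This is linear in $T$ and in each $s_i$. The next lemma is in the spirit of Flanders' theorem on spaces of matrices of bounded rank \cite{Fla62}.

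\begin{lem}\label{l:tensor}
If all maps $G_{j,\bar s}$ have rank at most $\rho$ on a subspace $\CV\subseteq\F^{Z^r}$, then $\dim\CV$ is bounded in terms of $r$ and $\rho$.
\end{lem}
\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. Let $T^s$ be obtained by summing the first coordinate of $T$ over $s$. By the induction hypothesis, applied to their images, the maps $T\mapsto T^s$ have rank at most some $m=m(r,\rho)$ on $\CV$. The same holds for sums over the second coordinate.

Choose $T_1,s_1,\dots,T_n,s_n$, with $n$ maximal, so that $T_i\in\CV$, $T_i^{s_h}=0$ for $h<i$, and $T_i^{s_i}$ is not in $W_i=\sum_{h<i}\CV^{s_h}$. Let $g_i$ be a functional that vanishes on $W_i$ and satisfies $g_i(T_i^{s_i})=1$. The matrix $N_h=(g_j(T_i^{s_h}))_{i,j}$ has entry $1$ at $(h,h)$, and is zero where $i>h$ or $j>h$. Choosing the coefficients $\gamma_n,\dots,\gamma_1$ in turn, we can make every lower right principal minor of $\sum_h\gamma_hN_h$ non-zero. For $s=\sum_h\gamma_hs_h$ the map $T\mapsto T^s$ then has rank at least $n$. So $n\le m$.

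The common kernel $\CV'$ of the maps $T\mapsto T^{s_i}$ has codimension at most $m^2$ in $\CV$. By maximality, $T^s\in W_{n+1}$ for all $T\in\CV'$ and all $s$. The space $W_{n+1}$ has dimension at most $m^2$, so its members are determined by their entries at $m^2$ fixed places. Hence a member of $\CV'$ is determined by its slices at $m^2$ fixed values of the second coordinate. Each slice ranges over a space of dimension at most $m$. Thus $\dim\CV\le m^2+m^3$.
\end{proof}

\subsection{Types of elements}

\begin{prop}\label{p:types}
For every formula $\varphi(x;u_1,\dots,u_r)$ with colours there is $c$ such that, for $A\in\CC$ and non-empty $Z\subseteq A$, the elements $a\in A$ define at most $c|Z|$ different relations $T_a=\varphi(a;\cdot)\cap Z^r$.
\end{prop}
\begin{proof}
Suppose not. Given $\ell$, we choose $\varepsilon$ small, then $N$ by Lemma~\ref{l:sample}, and then $L$ large. Take a minimal non-empty $Z$ with more than $L|Z|$ relations $T_a$. Its size tends to infinity with $L$. For $z\in Z$, let $A_z$ be the set of all $a$ for which there is $a'$ such that $T_a\ne T_{a'}$ but the two relations agree on $(Z\setminus\{z\})^r$. By minimality, $A_z$ gives more than $L$ relations $T_a$.

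By Lemma~\ref{l:tensor}, some $G_{j,\bar s}$ has rank at least $2^rN$ on their span. Write each $s_i$ as the sum of a uniformly random set and another set. This expresses $G_{j,\bar s}$ as a sum of $2^{r-1}$ maps, each given by a uniformly random tuple of sets. So a random tuple gives rank at least $N$ with probability at least $2^{-r}$. By averaging, there is one choice of $j,\bar s$ such that, for at least $|Z|/(r2^r)$ elements $z$, the sets
\[ G(a)=G_{j,\bar s}(T_a),\qquad a\in A_z, \]
take at least $N$ values. By Lemma~\ref{l:sample}, there is $Z'\subseteq Z$ of size $\lceil\varepsilon|Z|\rceil$ on which these sets have at least $\ell$ traces, for at least half of those $z$. Call such $z$ \emph{good}.

The relation $w\in G(a)$ is defined by a formula with colours. By Lemma~\ref{l:binary}, a set $B$ of at most $c_1|Z'|$ elements represents all traces $G(a)\cap Z'$. Apply that lemma again, to the relation between $z$ and $b$ which says that $G(a)\cap Z'=G(b)\cap Z'$ for some $a\in A_z$. It shows that there are at most $c_1c_2|Z'|$ different families $\{G(a)\cap Z':a\in A_z\}$. The constants depend only on $\varphi$ and $\CC$. So for small $\varepsilon$, there are distinct good elements $z_1,\dots,z_\ell$ with the same family, and this family contains distinct sets $\tau_1,\dots,\tau_\ell$.

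We now let $\ell$ tend to infinity. By \eqref{eq:select}, after passing to a subsequence, there are $w_j\in Z'$ such that $\tau_j$ separates $w_j$ from all earlier $w_h$. By the product Ramsey theorem, we can make $(z_i)$ and $(w_j)$ mutually indiscernible for any given finite set of formulas with colours. By compactness we obtain, in a model of the theory of the coloured class:
\begin{itemize}
\item mutually indiscernible sequences $(z_i)_{i\in\RR}$ and $(w_j)_{j\in\RR}$, each of distinct elements of $Z$,
\item an element $a$ such that $G(a)$ is not constant on $(w_j)_j$, and
\item an element $a'$ such that $T_a\neq T_{a'}$ but the two agree on $(Z\setminus\{z_0\})^r$.
\end{itemize}
At most $r$ elements can take the place of $z_0$ in the last condition. So $a$ or $a'$ cuts $(z_i)_i$, by (M2). Since $a$ cuts $(w_j)_j$, condition (M1) shows that $a$ does not cut $(z_i)_i$, and then that $a'$ does not cut $(w_j)_j$.

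For non-empty $S\subseteq\{z_0,\dots,z_r\}$, define $G_S$ like $G$, but summing in \eqref{eq:contract} only over tuples that avoid $S$. If $z_0\in S$, then $G_S(a)=G_S(a')$, which is constant on $(w_j)_j$. As $(z_i)_i$ is indiscernible over $a$ and $(w_j)_j$, the set $G_S(a)$ is constant on $(w_j)_j$ for every such $S$. An $r$-tuple misses at least one of $z_0,\dots,z_r$, so it avoids an odd number of the sets $S$. Therefore $G(a)=\sum_S G_S(a)$ is constant on $(w_j)_j$, a contradiction.
\end{proof}

\subsection{Traces of thin sets}

\begin{prop}\label{p:traces}
For every thin formula $\psi$ there is $c$ such that, for $A\in\CC$ and non-empty $U\subseteq A$, the instances of $\psi$ have at most $c|U|$ traces on $U$.
\end{prop}
\begin{proof}
Suppose not. Given $\ell$, choose $\varepsilon$ small and then $L$ large, and take a minimal non-empty $U$ with more than $L|U|$ traces. For $z\in U$, let $\CR_z$ be the family of sets $\tau\subseteq U\setminus\{z\}$ such that both $\tau$ and $\tau\cup\{z\}$ are traces. By minimality, $|\CR_z|>L$. By Lemma~\ref{l:sample}, there is $U'\subseteq U$ of size $\lceil\varepsilon|U|\rceil$ on which $\CR_z$ has at least $\ell$ traces, for at least half of all $z$. Each such $z$ satisfies, for some $\bar w\in (U')^\ell$, the formula
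\[ \text{``$\CR_z$ has at least $\ell$ traces on $\{w_1,\dots,w_\ell\}$''.} \]
Apply Proposition~\ref{p:types} to this formula, with $U$ as a colour. Its constant depends on $\ell$ but not on $\varepsilon$. So, by taking $\varepsilon$ small, we can make as many elements $z$ as we wish satisfy it with the same $\bar w$. Among them are distinct $z_1,\dots,z_\ell$, outside $\bar w$, whose families have $\ell$ distinct traces $\tau_1,\dots,\tau_\ell$ on $\bar w$ in common.

Thus for all $i,j$ there are two instances of $\psi$ that have trace $\tau_j$ on $\bar w$, and whose traces on $U$ differ exactly at $z_i$. Pass to a limit as in the previous proof. We obtain mutually indiscernible sequences $(z_i)_i$ and $(w_j)_j$ in $U$, and two instances that are not constant on $(w_j)_j$ and differ on $(z_i)_i$ exactly at $z_0$. One of them has both sequences as directions, contrary to thinness.
\end{proof}

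\section{Quantifying over families of thin sets}\label{s:quantifying}

Fix a thin formula $\psi$. For $A\in\CC$, let $\CR$ be the family of non-empty sets defined by its instances. We would like to apply Theorem~\ref{t:co} to the incidence graph between $A$ and $\CR$. The members of $\CR$ are named by tuples, so the logic has no direct way to quantify over subfamilies. Linear independence provides one.

\begin{lem}\label{l:adjoin}
Suppose fixed formulas with colours define disjoint subfamilies $\CI_1,\dots,\CI_q$ of $\CR$, each linearly independent over $\F$. Then the incidence graph between $A$ and $\bigcup_\gamma\CI_\gamma$ has rank-width bounded in terms of $\CC$ and the formulas.
\end{lem}
\begin{proof}
Formulas with colours about the incidence graph can be translated into formulas with colours about $A$. A member of $\CI_\gamma$ is represented by a tuple that defines it. A subfamily of $\CI_\gamma$ is represented by a set $S\subseteq A$, which stands for $\{C\in\CI_\gamma:|C\cap S|\text{ is odd}\}$. By independence, every subfamily arises in this way. The size of a subfamily $\mathcal J$ equals the size of any minimal $B\subseteq A$ whose subsets select all subfamilies of $\mathcal J$. So parity can be translated too.

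If the rank-width were unbounded, the incidence graphs would transduce all grids, by Theorem~\ref{t:co}, and hence all graphs \cite{CE12}. Then one of the edge formulas of the transduction would have unbounded VC-dimension. So would its translation, contrary to Proposition~\ref{p:nip} for the coloured class.
\end{proof}

It remains to divide $\CR$, definably, into boundedly many independent families. We first divide it into small groups, which need not be definable. For this we use Haussler's packing lemma in the following form.

\begin{thm}[\cite{Hau95}, see also \cite{Mus16}]\label{t:packing}
For every $c$ there is $K$ with the following property. Suppose a family of subsets of an $m$-element set has at most $ct$ traces on any $t\geq1$ points, and any two of its members differ in at least $\delta\ge1$ points. Then it has at most $K(1+m/\delta)$ members.
\end{thm}

\begin{lem}\label{l:groups}
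There is a constant $d$ such that, for every $A\in\CC$, we can partition $\CR$ into possibly empty \emph{groups} $\Gamma_1,\dots,\Gamma_n$ of size at most $d$, and choose $\alpha_1,\dots,\alpha_n\subseteq A$, so that $|C\cap\alpha_i|$ is odd for $C\in\Gamma_i$, and even for $C\in\Gamma_j$ with $j>i$.
\end{lem}
\begin{proof}
Maintain a partition of $A$ into clusters, initially singletons, and let $U$ contain one element of each cluster. Call $C\in\CR$ \emph{live} if it is a union of clusters. By Proposition~\ref{p:traces}, at most $c|U|$ sets are live.

Associate with $u\in U$ the collection of live sets containing it. These collections have $O(t)$ traces on any $t$ live sets, by Proposition~\ref{p:types} applied to $\psi$ and the parameters of those sets. Let $K$ be given by Theorem~\ref{t:packing} and put $d=\lceil 2Kc\rceil$. If every two elements of $U$ are separated by more than $d$ live sets, then $|U|\le K+|U|/2$, so at most $d$ sets are live. Hence, whenever $|U|\ge2$, some $u\ne v$ in $U$ are separated by at most $d$ live sets.

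Let these sets form the next group $\Gamma_i$, put $\alpha_i=\{u,v\}$, and merge the clusters of $u$ and $v$. The members of $\Gamma_i$ are exactly the sets that cease to be live. When one cluster remains, the last group is $\CR\cap\{A\}$, and $\alpha_n$ is any singleton.
\end{proof}

A family with at most one member in each group is therefore linearly independent. For a map $h\colon A\to\F^t$, put $h(C)=\sum_{a\in C}h(a)$. The map $h$ is given by $t$ colours, and the value $h(C)$ is definable using parity. Call $C\in\CR$ \emph{isolated by $h$} if no other member of its group has the same value.

\begin{lem}\label{l:isolated}
For every $t$ there is $k$ such that, for all $A\in\CC$ and $h\colon A\to\F^t$, the incidence graph between $A$ and the sets isolated by $h$ has rank-width at most $k$.
\end{lem}
\begin{proof}
For each $\gamma\in\F^t$ we construct $g_\gamma\colon A\to\F^d$. Start from zero and, for $i=n,\dots,1$, add a vector $\beta_i$ to the value of each element of $\alpha_i$. This adds $\beta_i$ to $g_\gamma(C)$ for $C\in\Gamma_i$, and does not affect the groups already treated. If exactly one $C\in\Gamma_i$ has $h(C)=\gamma$, choose $\beta_i$ so that $g_\gamma(C)=0$. Otherwise choose it so that $g_\gamma$ is non-zero on all of $\Gamma_i$, which is possible as $2^d>d$.

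The definable family $\CI_\gamma=\{C\in\CR: h(C)=\gamma,\ g_\gamma(C)=0\}$ now consists of the isolated sets of value $\gamma$. It has at most one member in each group, so Lemma~\ref{l:adjoin} applies.
\end{proof}

A random $h$ isolates most sets. We use this to show that some $h$ isolates all of them.

\begin{thm}\label{t:incidence}
For a thin formula $\psi$, the incidence graphs between $A$ and $\CR$, for $A\in\CC$, have bounded rank-width.
\end{thm}
\begin{proof}
Let $\Delta$ be the set of vectors $C+C'$, where $C\ne C'$ belong to the same group. We claim that there is a constant $K$ such that every subspace $\Lambda$ of $\F^A$ contains at most $K\dim\Lambda$ members of $\Delta$.

Suppose $\Lambda$ contains $m$ of them. Choose at least $m/d^2$ distinct ones, $D_e=C_e+C'_e$, that come from different groups. Fix $t$ with $2^t\ge4d$. A uniformly random $h\colon A\to\F^t$ fails to isolate a given set with probability at most $1/4$. So some $h$ isolates both $C_e$ and $C'_e$ for at least half of the indices $e$. Keep only these indices. By Lemma~\ref{l:isolated}, the family of all $C_e$ and $C'_e$ has branch-width at most a constant $k$.

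The vectors $C_e$ are independent. After discarding at most $\dim\Lambda$ further indices, their span $W$ meets $\Lambda$ only in zero. Modulo $W$ we have $C'_e=D_e$. These vectors are distinct and non-zero modulo $W$, and they have rank at most $\dim\Lambda$. By Lemma~\ref{l:binary}(2),
\[ \frac{m}{2d^2}-\dim\Lambda\ \le\ 3\cdot4^k\dim\Lambda, \]
which proves the claim.

By the matroid partition theorem \cite{Edm65}, the claim implies that $\Delta$ is a union of $K$ independent sets, where we take $K$ to be an integer. For each of them choose a linear functional that equals $1$ on all its members. Together these functionals give $h\colon A\to\F^K$ that vanishes on no member of $\Delta$. This $h$ isolates every set in $\CR$, and Lemma~\ref{l:isolated} completes the proof.
\end{proof}

\section{The grid theorem and FVM operations}\label{s:main}

We now drop the standing assumption on $\CC$ and put the pieces together.

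\begin{thm}\label{t:main}
For a class $\CC$ of finite structures over a finite relational signature, the following are equivalent.
\begin{enumerate}
\item $\CC$ has bounded width.
\item $\CC$ is composable.
\item $\CC$ is contained in the image of the finite binary trees under an MSO transduction.
\item $\CC$ is contained in a class whose CMSO satisfiability problem is decidable.
\item $\CC$ is contained in a class whose \Ctwo{} satisfiability problem is decidable.
\item No \Ctwo{} transduction produces all square grids from $\CC$.
\end{enumerate}
\end{thm}
\begin{proof}
The implications from (1) down to (6) are known. The first is Lemma~\ref{l:composable}. The evaluation of terms built from disjoint unions and quantifier-free operations is an MSO transduction \cite{BC06,CE12}, which gives (3). Sentences translate backwards along transductions, and CMSO is decidable on finite trees, which gives (4) and hence (5). Square grids form an MSO-definable class with an undecidable MSO theory \cite{See91,CE12}, so backwards translation also shows that (5) implies (6).

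Assume (6), so that $\CC$ is tame. Take $\psi$ and $f$ from Theorem~\ref{t:detect}, and let $k$ bound the rank-width in Theorem~\ref{t:incidence}. For $A\in\CC$, take a decomposition of the incidence graph on $A\cup\CR$ that witnesses this bound, and restrict it to $A$. Each side of the restriction has the form $X=Y\cap A$, where the adjacency matrix between $Y$ and its complement has rank at most $k$.

Let $n=4^k+1$ and suppose that $X$ has index greater than $f(n)$. Take the pairs $x_i,y_i$ from Theorem~\ref{t:detect}. The elements $x_i\in Y$ have at most $2^k$ different neighbourhoods outside $Y$, and the elements $y_i\notin Y$ have at most $2^k$ different neighbourhoods inside $Y$. So there are $i<j$ for which both neighbourhoods agree. Some $C\in\CR$ separates $x_i$ from $x_j$ and $y_i$ from $y_j$. The first property forces $C\in Y$ and the second forces $C\notin Y$, a contradiction. Hence $A$ has width at most $f(n)$.
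\end{proof}

\subsection{Decidable theories}
In an infinite structure, we read the parity predicate as ``finite and of even size''.

\begin{cor}\label{c:seese}
If a class of finite or infinite structures over a finite relational signature has a decidable \Ctwo{} theory, then its finite induced substructures form a composable class.
\end{cor}
\begin{proof}
Finiteness of a set is definable from parity. Relativising a sentence to an existentially quantified finite non-empty set reduces satisfiability in the finite substructures to satisfiability in the class. Now apply Theorem~\ref{t:main}.
\end{proof}

\subsection{Completeness of the classical operations}
Finally we return to \eqref{eq:fvm}, with $\equiv_k$ denoting equivalence in \Ctwo{} up to quantifier rank $k$. The operations below may have any finite arity and may change the signature. They need not be definable in any logic.

\begin{cor}\label{c:fvm}
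Let $H_1,\dots,H_m$ be computable operations on finite relational structures that satisfy \eqref{eq:fvm} for all sufficiently large $k$. Then, in each signature, the structures they generate from finitely many initial structures form a composable class.
\end{cor}
\begin{proof}
Given a sentence, choose $k$ at least its quantifier rank and large enough for \eqref{eq:fvm}. Start with the list of initial structures. Repeatedly apply the operations to listed structures, and add a result whenever it is not $\equiv_k$-equivalent to one already listed. The relation $\equiv_k$ is decidable on finite structures and has finitely many classes, so the process terminates. By \eqref{eq:fvm} and induction on terms, every generated structure is equivalent to a listed one. Thus satisfiability in the generated class is decidable, and Theorem~\ref{t:main} applies.
\end{proof}

\section{Conclusion}

We have shown that, for finite relational structures and MSO with parity, grids are the only obstruction to the composition method. New FVM theorems for this logic, such as those one may seek with the categorical methods of \cite{JMS25}, can give more convenient ways of building structures. Finitely many computable operations of this kind cannot produce a class that lies beyond disjoint unions and quantifier-free operations.

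Two limitations should be noted. First, we make no claim about plain MSO. Parity enters through Theorem~\ref{t:co}, through the sums \eqref{eq:contract}, and through the coding of subfamilies in Section~\ref{s:quantifying}. Second, the formula $\psi$ and the function $f$ come from compactness. The proof therefore gives no explicit bound on the width, and the transduction that produces grids may depend on the class. A quantitative version would be a natural next step.

\end{document}
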